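# Approximation of Yang–Mills metrics by induced metrics, for all Gieseker stable sheaves

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $X$ be a connected complex projective manifold of dimension $n$. Give the very ample bundle $\mathcal O(1)$ a Hermitian metric whose Chern form $\omega$ is Kähler, and put $dv=\omega^n/n!$ and $V=\int_X dv$. For a torsion-free sheaf $E$ of rank $r$, set $W_k=H^0(X,E(k))$ and $c_k=\dim W_k/(rV)$.

A metric $h$ on $E$ gives an $L^2$ product $L_k(h)$ on $W_k$. Conversely, an inner product $M$ on $W_k$ induces a quotient metric $I_k(M)$ on $E$. We study the minima of the Kempf–Ness functional
$$\mathcal{KN}_k(M)=\frac12\log\det M-\frac{c_k}{2}\int_X\log\det I_k(M)\,dv .$$
The metrics that they induce are called *$k$-balanced*.

Drouet [Dr] considered a stable bundle of rank two on a curve. Her main theorem approximates the Yang–Mills metric in $L^2_1$ by minimising $\mathcal{KN}_k$ over $L_k(U)$, where $U$ is a compact convex set of metrics already containing the solution. She proposed to treat the unrestricted minimum.

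Wang settled this for bundles in any dimension. Balanced metrics exist for all large $k$ exactly when the bundle is Gieseker polystable [W1]. If it is *slope* stable, they converge smoothly to a conformal multiple of the Yang–Mills metric [W2]. Hashimoto and Keller extended existence to Gieseker stable torsion-free sheaves [HK2, Theorem 5.8]. The iteration that computes balanced metrics is studied in [IP, Se].

To our knowledge, [W2] remains the best convergence theorem. It perturbs the metric of Donaldson and Uhlenbeck–Yau [Do, UY]. It therefore does not cover sheaves with singularities, a gap noted in [A], or Gieseker stable bundles that are not slope stable. We determine the limit in all these cases. Below, $\operatorname{Gr}E$ is the graded sheaf of a filtration with slope stable quotients, and $\phi$ is a function depending only on $\omega$.

**Theorem** (cf. Theorem 4.2). *Let $E$ be a Gieseker polystable torsion-free sheaf. Outside $Z=\operatorname{Sing}(\operatorname{Gr}E)$, the balanced metrics converge smoothly, modulo gauge, to $e^\phi h_{YM}$, where $h_{YM}$ is the admissible Yang–Mills metric of $(\operatorname{Gr}E)^{**}$. If $E$ is slope stable, no change of gauge is needed. If $E$ is locally free, the curvature blows up exactly on $Z$, and its multiplicities in codimension two are those of $(\operatorname{Gr}E)^{**}/\operatorname{Gr}E$.*

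For bundles, this is the limit known for the Yang–Mills flow [DW, SW]. The theorem follows from a compactness statement in which the sheaf may vary.

**Theorem** (cf. Theorem 4.1). *Take $k_i$-balanced metrics, with $k_i\to\infty$, on slope semistable sheaves with a fixed Hilbert polynomial. A subsequence converges smoothly, outside an analytic set of codimension at least two, to $e^\phi$ times an admissible Yang–Mills metric.*

Uhlenbeck's compactness theorem is not available here, because balanced metrics can have infinite energy. Instead we test the balanced equation on concentrated sections. This shows that both $h$ and $h^{-1}$ are approximate subsolutions for the heat semigroup at time $1/k$, with no assumption on the curvature.

For a slope stable bundle the proof does not use the Donaldson–Uhlenbeck–Yau theorem. Together with [W1], it thus reproves that theorem for polarised manifolds. A conditional proof by Fubini–Study metrics was given in [HK1]. We leave open the case of singular $X$, and the rate of convergence of the connections outside Wang's setting.

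# Part I. Stability: sheaves and metrics

## Introduction

We collect the algebraic and analytic facts used to identify the limit. General references are [HL] and [BS].

## 1. Stable sheaves and their degenerations

Let $\operatorname{Sing}E$ be the set where $E$ is not locally free, and $X_E$ its complement. The slope is $\mu(E)=c_1(E)\cdot[\omega]^{n-1}/r$. A slope semistable sheaf has a filtration $0=E_0\subset\dots\subset E_J=E$ whose quotients $G_j$ are torsion-free and slope stable of slope $\mu(E)$. We fix one and put $\operatorname{Gr}E=\bigoplus G_j$. For an irreducible $Y\subset X$ of codimension two, $\ell_Y(E)$ is the length of $E^{**}/E$ at the generic point of $Y$.

**Theorem 1.1** ([HL, 3.3.7, 3.3.8, 4.4.2]).

1. (Maruyama) *Torsion-free sheaves with a given Hilbert polynomial and a given lower bound on $\mu_{\min}$ form a bounded family.*
2. (Le Potier–Simpson) *If $G$ is slope semistable of rank $r'\le r$, then $h^0(G(m))\le r'V\,[m+\mu(G)/\deg X+C]_+^n$, with $C=C(X,r)$.*
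3. (Simpson) *If $E_\infty$ is a flat limit of torsion-free sheaves, there are a torsion-free $E'$ with the same Hilbert polynomial and a morphism $E_\infty\to E'$ whose kernel is the torsion of $E_\infty$.*

The next lemma follows Langton's method [La].

**Lemma 1.2.** *Let $E$ be slope semistable and $Z=\operatorname{Sing}(\operatorname{Gr}E)$. Let $\mathcal E$ be a flat family over $R=\mathbb C[[t]]$ with generic fibre $E\otimes\mathbb C((t))$. Suppose that the special fibre $E'$ is torsion-free and that $E'^{**}$ is slope polystable. Then*
$$\operatorname{Sing}E'\subset Z,\qquad E'^{**}\cong(\operatorname{Gr}E)^{**},\qquad \ell_Y(E')=\ell_Y(\operatorname{Gr}E)\ \text{ for all }Y.$$
*If $E$ is slope stable, then $E'\cong E$.*

**Proof.** Intersect $\mathcal E$ with the filtration of its generic fibre. The graded pieces $\mathcal G_j$ have no $t$-torsion, so they are flat. We obtain a filtration $E'_j$ of $E'$ whose quotients $G'_j$ have the Hilbert polynomials of the $G_j$. As $E'$ is slope semistable, so is each $E'_j$, and the torsion of $G'_j$ has codimension at least two.

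After multiplication by a power of $t$, we have $\mathcal G_j\subset G_j\otimes R$ and $\mathcal G_j\not\subset t\,G_j\otimes R$. The quotient $T$ is killed by a power of $t$. Reduction modulo $t$ gives
$$0\to T[t]\to G'_j\xrightarrow{\ \pi_j\ }G_j\to T/tT\to0,\qquad \pi_j\ne0 ,$$
where $T[t]$ is the kernel of $t$. The image of $\pi_j$ is a quotient of $E'_j$, so it has slope at least $\mu(E)$. By stability of $G_j$ it has full rank. Thus $T[t]$ is the torsion of $G'_j$. Since $T$ and $T[t]$ have the same support, $\pi_j$ is an isomorphism wherever $G'_j$ is torsion-free. This proves the last assertion.

Suppose that $E'_{j-1}$ is locally free off $Z$. It agrees in codimension one with its saturation in $E'_j$, hence agrees with it off $Z$. There $G'_j$ is torsion-free, so $G'_j\cong G_j$, and $E'_j$ is locally free. Induction gives $\operatorname{Sing}E'\subset Z$.

By polystability the filtration $(E'_j)^{**}$ of $E'^{**}$ splits. Its quotients are $(G'_j)^{**}\cong G_j^{**}$. Finally, $T[t]$ and $T/tT$ have the same length at the generic point of $Y$. The snake lemma therefore gives $\ell_Y(E')=\sum_j\ell_Y(G_j)$. ∎

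## 2. Yang–Mills metrics

A metric on $E$ means a smooth Hermitian metric on $E|_{X_E}$. Put
$$K(h)=\tfrac{\sqrt{-1}}{2\pi}\Lambda_\omega F_h,\qquad \square=-\tfrac1{4\pi}\nabla^*\nabla,\qquad \lambda=\frac{\mu(E)}{(n-1)!\,V}.$$
Then $K(e^uh)=K(h)-\square u$. The metric $h$ is *Yang–Mills* (Hermitian–Einstein) if $K(h)=\lambda\,\mathrm{Id}$. It is *admissible* if, in addition, $F_h\in L^2$.

**Theorem 2.1** ([BS]). *A slope polystable reflexive sheaf has an admissible Yang–Mills metric, unique up to automorphisms. Local sections of the sheaf and of its dual have locally bounded norm.*

**Lemma 2.2.** *Let $Z$ be analytic of codimension at least two, and let $\delta$ be the distance to $Z$. If $u\in C^\infty(X\setminus Z)$ satisfies $\square u\ge0$ and $u\le C(1+|\log\delta|)$, then $u$ is constant.*

**Proof.** Let $\Gamma\in L^1$ be the Green potential of the volume measures of the components of $Z$. Then $\square\Gamma$ is constant off $Z$, and Lelong's lower bound for volumes gives $\Gamma\ge c\delta^{-2}-C$. So $u-\varepsilon\Gamma$ tends to $-\infty$ along $Z$, and satisfies $\square(u-\varepsilon\Gamma)\ge-C\varepsilon$ on all of $X$ as a distribution. Hence it exceeds its mean by at most $C\varepsilon$. Letting $\varepsilon\to0$ shows that $u$ is bounded above by its mean. ∎

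**Definition 2.3.** We write $(E_i,h_i)\to(E',h')$ on an open set $\Omega$ if the following holds on every $\Omega'\Subset\Omega$. For large $i$ there are smooth bundle isomorphisms $E'|_{\Omega'}\to E_i|_{\Omega'}$ under which the metrics and the $\bar\partial$-operators converge in $C^\infty$.

The Chern connections then converge smoothly modulo unitary gauge transformations.

# Part II. Metrics on $E$ and on $W_k$: passage to the limit

## Introduction

This part states the theorems and deduces them from three estimates, which are proved in Part III.

## 3. The maps $L_k$, $I_k$ and the minima of $\mathcal{KN}_k$

Take $k$ so large that $E(k)$ is globally generated and has no higher cohomology. We identify metrics on $E$ and $E(k)$ using the metric of $\mathcal O(1)$, and define
$$L_k(h)(s,s)=\|s\|^2=\int_X|s|_h^2\,dv,\qquad |e|^2_{I_k(M)}=\min\{M(s,s):s(x)=e\}.$$
The functional $\mathcal{KN}_k$ is geodesically convex, and its critical points are the solutions of $M=c_kL_kI_k(M)$ [W1]. So $h$ is $k$-balanced when $h=c_kI_kL_k(h)$. Equivalently, the evaluation maps on $(W_k,L_k(h))$ satisfy
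$$\mathrm{ev}_x\,\mathrm{ev}_x^*=c_k\,\mathrm{Id}\qquad(x\in X_E).\tag{1}$$

Let $S$ be the Riemannian scalar curvature divided by $8\pi$, and $\bar S$ its mean. By Riemann–Roch,
$$c_k=k^n\big(1+\kappa/k+O(k^{-2})\big),\qquad\kappa=\lambda+\bar S.$$
Define $\phi$ by $\square\phi=S-\bar S$ and $\int\phi\,dv=0$. Then $e^{-\phi}h$ is Yang–Mills exactly when $K(h)+S-\kappa=0$.

## 4. Limits of balanced metrics

### 4.1. Statement of the results

Fix a Hilbert polynomial $\chi$.

**Theorem 4.1.** *Let $k_i\to\infty$. Let $h_i$ be a $k_i$-balanced metric on a slope semistable torsion-free sheaf $E_i$ with Hilbert polynomial $\chi$. Along a subsequence, the $E_i$ have a limit $E_\infty$ in a Quot scheme with the following properties.*

1. *$E_\infty$ is torsion-free, and $E_\infty^{**}$ is slope polystable.*
2. *On $X_{E_\infty}$ we have $(E_i,h_i)\to(E_\infty,h_\infty)$, where $e^{-\phi}h_\infty$ is an admissible Yang–Mills metric on $E_\infty^{**}$.*
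3. *$K(e^{-\phi}h_i)-\lambda=O(1/k_i)$ in $C^l_{\rm loc}(X_{E_\infty})$ for every $l$.*
4. *Let $Y$ be a component of $\operatorname{Sing}E_\infty$ of codimension two. Let $\Sigma$ be a small complex two-dimensional ball transverse to $Y$ at a general point. If the $E_i$ are locally free near $\overline\Sigma$, then*
$$\lim_i\int_\Sigma \mathrm{ch}_2(E_i,h_i)=\int_\Sigma\mathrm{ch}_2(E_\infty^{**},h_\infty)-\ell_Y(E_\infty).\tag{2}$$

**Theorem 4.2.** *Let $E$ be Gieseker polystable and torsion-free, and let $h_k$ be $k$-balanced. Put $Z=\operatorname{Sing}(\operatorname{Gr}E)$, and let $h_{YM}$ be an admissible Yang–Mills metric on $(\operatorname{Gr}E)^{**}$.*

1. *On $X\setminus Z$ the whole sequence satisfies $(E,h_k)\to((\operatorname{Gr}E)^{**},e^\phi h_{YM})$. Moreover $K(e^{-\phi}h_k)-\lambda=O(1/k)$ in every $C^l_{\rm loc}(X\setminus Z)$.*
2. *If $E$ is slope stable, then $a_kh_k\to e^\phi h_{YM}$ in $C^\infty_{\rm loc}(X_E)$ for suitable constants $a_k>0$.*
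3. *If $E$ is locally free, then (2) holds with multiplicity $\ell_Y(\operatorname{Gr}E)$. Moreover $\sup_B|F_{h_k}|\to\infty$ for every open set $B$ meeting $Z$.*

**Remark.** On a curve, torsion-free sheaves are locally free. Theorem 4.1(3) then gives, by contradiction, $\|K(e^{-\phi}h)-\lambda\|_{C^l}\le C_l/k$ for large $k$. This holds uniformly over all $k$-balanced semistable bundles of given rank and degree, including those near the strictly semistable locus.

### 4.2. The estimates taken from Part III

The sheaves below are slope semistable with Hilbert polynomial $\chi$. Constants may depend on $X$, $\omega$ and $\chi$, but not on the sheaf or on $k$.

**Proposition 4.3.** *There is a constant $C_0$, independent of $m$, with the following property. For each $m\ge1$ and all $k\ge k_0(m)$, every $k$-balanced $h$ and every $s\in H^0(E(m))$ satisfy*
$$|s|_h^2\le A_m\|s\|^2,\qquad A_m=m^n(1+C_0/m).$$

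**Proposition 4.4.** *Let $h_D$ be a smooth metric on the line bundle $\det E$ over $X$, with $|K(h_D)|\le A$. If $h$ is $k$-balanced and $k$ is large, then $\psi=\log(\det h/h_D)$ is bounded below and $\int(\psi-\inf\psi)\,dv\le C(A)$.*

**Proposition 4.5.** *Let $h_i$ be $k_i$-balanced on $E_i$, with $k_i\to\infty$. Let $\iota_i:\mathcal O(-m)^r\to E_i$ be morphisms that are invertible on an open set $U$, and put $g_i=\iota_i^*h_i$. Suppose that $g_i\le C$ on $X_{E_i}$ and that $g_i\ge c>0$ on $U$. Then a subsequence converges in $C^\infty_{\rm loc}(U)$, and along it $K(g_i)+S-\kappa=O(1/k_i)$ in every $C^l_{\rm loc}(U)$.*

### 4.3. Examples

Let $\mathcal I_x$ be the ideal of a point on a surface. Each $h_k$ on $\mathcal I_x$ behaves like $|z|^{-2}$ at $x$, so its curvature is not in $L^2$. Nevertheless, the normalised $h_k$ converge off $x$ to a smooth metric on $\mathcal O_X$.

Next, let $G$ be a slope stable bundle of rank two on $\mathbb P^2$ with $c_1=0$ and $c_2\ge3$. Since $H^2(G)=0$, there is a locally free extension $0\to G\to E\to\mathcal I_x\to0$. The only proper nonzero saturated subsheaf of degree zero is $G$. Its reduced Hilbert polynomial is smaller than that of $E$, because $(2-c_2)/2<(2-c_2)/3$. So $E$ is Gieseker stable but not slope stable. Its balanced connections converge to the Yang–Mills connection of $G\oplus\mathcal O$, up to the factor $e^\phi$, and lose one unit of charge at $x$.

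### 4.4. Proof of Theorem 4.1

The use of orthonormal bases to take limits in a Quot scheme follows the Yang–Mills case [GSTW]. Step 2 adapts an argument of Simpson [Si2], and Step 4 is modelled on [SW].

Fix a large $m$, depending only on $X,\omega,\chi$; the requirements on it appear below. In particular all $E_i$ are $m$-regular. Put $N=\chi(m)$. An $L^2$-orthonormal basis $s_1,\dots,s_N$ of $H^0(E_i(m))$ defines a point $q_i:\mathcal O(-m)^N\to E_i$ of the Quot scheme $Q$. Pass to a subsequence with $q_i\to q_\infty:\mathcal O(-m)^N\to E_\infty$. Put $\Omega=X_{E_\infty}$. For the moment $E_\infty$ may have torsion.

**Step 1: convergence on $\Omega$.** Let $\mathcal U$ be the universal sheaf on $Q\times X$, and choose a smooth metric on $\det\mathcal U$. It restricts to metrics $h_D$ on $\det E_i$ with uniformly bounded curvature. Let $\psi_i=\log(\det h_i/h_D)$ and $\Theta_i=\sum_a s_a\otimes s_a^*$. The Cauchy–Binet formula gives
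$$\det\Theta_i=e^{\psi_i}\sum_{|I|=r}|s_I|^2_{h_D},\qquad s_I=\textstyle\bigwedge_{a\in I}s_a.\tag{3}$$

By Proposition 4.3, $\Theta_i\le A_m$. Also
$$\int(rA_m-\operatorname{tr}\Theta_i)\,dv=rVA_m-N\le Cm^{n-1}.$$
For $m$ large it follows that $\Theta_i\ge m^n/2$ on a set of volume at least $V/2$. By Proposition 4.4, $\psi_i\le\inf\psi_i+C$ on a set of volume at least $9V/10$.

Fix a compact subset of $\Omega$ of volume at least $9V/10$. By flatness, $\mathcal U$ is locally free near $\{q_\infty\}\times\Omega$. So the sum in (3) is bounded on this compact set for large $i$. The three sets have a common point, and evaluating (3) there gives $\inf\psi_i\ge-C$.

Near $x\in\Omega$, choose $I$ such that $(s_a)_{a\in I}$ is a frame for $q_\infty$, and hence for $q_i$ when $i$ is large. Its Gram matrix $g_i$ is bounded above on all of $X_{E_i}$ by Proposition 4.3. Near $x$ we have $\det g_i=e^{\psi_i}|s_I|^2_{h_D}\ge c$. Thus Proposition 4.5 applies.

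The transition matrices between these frames are holomorphic and converge. A diagonal argument gives a metric $h_\infty$ on $E_\infty|_\Omega$ such that $h=e^{-\phi}h_\infty$ is Yang–Mills, and gives assertion 3. To obtain the isomorphisms of Definition 2.3, identify each quotient with the orthogonal complement of its kernel in $\mathcal O(-m)^N$ and project orthogonally.

By dominated convergence, for every $s\in\mathbb C^N$,
$$\int_\Omega|s|^2_{h_\infty}dv=|s|^2_{\mathbb C^N},\qquad |s|^2_{h_\infty}\le A_m|s|^2_{\mathbb C^N}.\tag{4}$$

**Step 2: $E_\infty$ is torsion-free.** Take $E_\infty\to E'$ from Theorem 1.1(3). It is generically an isomorphism. Let $G$ be the last slope Harder–Narasimhan quotient of $E'$, of rank $r'$, and let $N'$ be the kernel of $\mathbb C^N\to H^0(G(m))$.

The sections in $N'$ generically lie in a subbundle of rank $r-r'$. For an orthonormal basis of $N'$, the endomorphism $\sum s\otimes s^*$ therefore has rank at most $r-r'$, and it is bounded by $A_m$. Integrating its trace gives $\dim N'\le(r-r')VA_m$. Hence
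$$h^0(G(m))\ge N-(r-r')VA_m\ge r'Vm^n(1-C/m).$$
Theorem 1.1(2) now gives $\mu_{\min}(E')\ge-C$, with $C$ **independent of $m$**.

By Theorem 1.1(1), we may have chosen $m$ so that every such $E'$ is $m$-regular. The map $\mathbb C^N\to H^0(E'(m))$ is injective by (4), and hence bijective. Thus $E_\infty\to E'$ is surjective. The Hilbert polynomials agree, so it is an isomorphism.

**Step 3: polystability and admissibility.** By (4), local sections of $E_\infty$ are bounded for $h$. Let $G\subset E_\infty$ be saturated of rank $r'$, with $\mu(G)\ge\mu(E_\infty)$. It is a subbundle outside a set $Z'\supset\operatorname{Sing}E_\infty$ of codimension at least two.

Write $\det(h|_G)=e^uh_0$, where $h_0$ is a Yang–Mills metric on the line bundle $\det G$. The Gauss–Codazzi equation gives
$$\square u=r'\,\frac{\mu(G)-\mu(E_\infty)}{(n-1)!\,V}+|\mathrm{II}|^2\ge0,$$
where $\mathrm{II}$ is the suitably normalised second fundamental form. The cokernel of $\bigwedge^{r'}G\to\det G$ is supported on $Z'$. By the Łojasiewicz inequality, $e^u$ therefore grows at most like a negative power of the distance to $Z'$.

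Lemma 2.2 shows that $u$ is constant. So the slopes are equal and $\mathrm{II}=0$. The orthogonal projection onto $G$ is then holomorphic, and it extends to $E_\infty^{**}$. Thus $E_\infty^{**}$ is slope polystable.

Let $h'$ be an admissible Yang–Mills metric on $E_\infty^{**}$, and put $f=h'^{-1}h$. Both metrics are Yang–Mills. By [Si1, Lemma 3.1], $\square\log\operatorname{tr}f\ge0$, and $\square\operatorname{tr}f\ge0$ with equality only where $\nabla f=0$.

Now $\operatorname{tr}f$ is the squared norm of the identity for $h\otimes h'^{-1}$. Local sections of $E_\infty\otimes E_\infty^*$ are bounded for this metric. The cokernel of $E_\infty\otimes E_\infty^*\to\mathcal End\,E_\infty$ is supported on $\operatorname{Sing}E_\infty$. So $\operatorname{tr}f$ also has at most polynomial growth, and Lemma 2.2 makes it constant. Hence $f$ is parallel and $h$ is admissible.

**Step 4: multiplicities.** Near a general point of $Y$, the sheaves $E_\infty^{**}$ and $\ker q_\infty$ are locally free, since the local ring at the generic point of $Y$ is regular of dimension two. The universal kernel is then locally free near $\{q_\infty\}\times\overline\Sigma$, and we give it a smooth metric. On $\Sigma$ consider the complexes
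$$\ker q_i\to\mathcal O(-m)^N\to E_i,\qquad \ker q_\infty\to\mathcal O(-m)^N\to E_\infty^{**}.$$

For a complex that is exact near $\partial\Sigma$, integrate the alternating sum of the forms $\mathrm{ch}_2$ and subtract the Chern–Simons boundary term. The result is its localised Chern character. When the complex resolves a sheaf of finite length, this equals that length [AH]. It is therefore $0$ for the first complex and $\ell_Y(E_\infty)$ for the second.

The boundary terms converge by Step 1. The first two bundles of the complex, with their metrics, converge on all of $\overline\Sigma$. Subtracting the two identities gives (2). ∎

### 4.5. Proof of Theorem 4.2

Apply Theorem 4.1 to any subsequence, with $E_i=E$. The point $q_\infty$ lies in the closure of the $GL_N$-orbit of a fixed quotient $q$ onto $E$. So $E_\infty$ is the special fibre of a family as in Lemma 1.2. That lemma shows that $E_\infty$ is locally free off $Z$ and that $E_\infty^{**}\cong(\operatorname{Gr}E)^{**}$. The limit is thus independent of the subsequence, which proves assertion 1.

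If $E$ is slope stable, then $E_\infty\cong E$. By Step 2, $q_\infty$ lies in the orbit of $q$ itself. Since $E$ is simple, this orbit is homeomorphic to $GL_N/\mathbb C^*$. Hence the orthonormal bases converge in $H^0(E(m))$ after multiplication by scalars. Their Gram matrices converge on $X_E$, and so do the rescaled metrics. Uniqueness of $h_{YM}$ up to scale gives assertion 2.

Let $E$ be locally free. Lemma 1.2 identifies the multiplicity in (2). By Stokes' theorem, the limiting difference of the two integrals is unchanged when $\Sigma$ is moved slightly. So the formula holds for the whole sequence.

Suppose that the curvature is bounded near $x$ along a subsequence. By [U], the limit extends as a holomorphic bundle across $x$. Thus $(\operatorname{Gr}E)^{**}$ is locally free at $x$. Dominated convergence and (2) show that each $G_j^{**}/G_j$ has codimension at least three near $x$. Consequently
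$$\mathcal Ext^1(G_j,\mathcal O)_x\cong\mathcal Ext^2(G_j^{**}/G_j,\mathcal O)_x=0.$$
If $E_{j-1}$ is free at $x$, the sequence $0\to E_{j-1}\to E_j\to G_j\to0$ therefore splits there. The saturated subsheaf $E_j\subset E$ is reflexive, so $G_j$ is reflexive at $x$, and hence free. Induction gives $x\notin Z$. ∎

# Part III. Heat kernel and concentrated sections

## Introduction

We prove Propositions 4.3–4.5. The concentrated sections are Bergman kernels of auxiliary smooth metrics, as in [T, Dr]. The comparison between the Berezin transform and the heat operator is due to Liu and Ma [LM]; see [KS] for bundles. The order structure of $I_kL_k$ is used for a different purpose in [Se]. All asymptotic expansions are applied to auxiliary metrics with known bounds.

## 5. Bergman kernel and heat kernel

Let $F$ be $\mathcal O(-m)$ or $\mathcal O(-m)^r$. Let $p$ range over a *bounded set* of metrics on $F$, meaning a set that is uniformly positive and bounded in every $C^l$. All estimates are uniform in $p$. We write $d$ for distance and $\Pi$ for parallel transport along a short geodesic.

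Let $H_t=e^{t\square}$ act on functions, or on $\operatorname{End}F$ using the Chern connection of $p$. It preserves the order on Hermitian endomorphisms. For $t\le1$ it is uniformly bounded on each $C^l$, and the standard estimates (see [BGV, Chapter 2]) are
$$|\nabla^lH_t(x,y)|\le Ct^{-n-l/2}e^{-cd^2/t},\qquad H_t(x,y)=t^{-n}e^{-\pi d^2/t}\big(\Pi+O(t+d^2)\big)+O(t^\infty),\tag{5}$$
the second near the diagonal. In particular the scalar kernel $\gamma=H_t(x,\cdot)$ satisfies
$$\int\gamma\log\gamma\,dv=-n\log t-n+O(t).\tag{6}$$

Let $P_k$ be the Bergman projection of $(F(k),p)$. We use three facts from [DLM] and [MM, §§4.1–4.2].

**(a)** Write $\beta=c_k^{-1}P_k(x,x)=1+b/k$. Then $b=K(p)+S-\kappa+O(1/k)$ in every $C^l$.

**(b)** Near the diagonal,
$$P_k(x,y)=k^ne^{-\pi kd^2/2}\,\Pi+O(k^{n-1}e^{-c\sqrt k\,d})+O(k^{-\infty}).$$
Away from the diagonal the kernel is $O(k^{-\infty})$. The term of relative order $k^{-1/2}$ vanishes because $\omega$ is Kähler.

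**(c)** If a smooth section $s$ is holomorphic on a ball of fixed radius about $x$, then $s(x)=P_ks(x)+O(k^{-\infty})\|s\|$.

For (c), recall that the kernel of $P_k$ agrees up to $O(k^{-\infty})$ with that of an average of the wave operators $\cos(\tau D)$, where $D$ is the Dolbeault–Dirac operator and $|\tau|$ is small [MM, Proposition 4.1.5]. Finite propagation speed gives $\cos(\tau D)s(x)=s(x)$.

Define the Berezin transform
$$\mathcal Bw(x)=c_k^{-1}\int P_k(x,y)\,w(y)\,P_k(y,x)\,dv(y).$$
It preserves order, and $\mathcal B1=\beta$. Comparing (b) with (5), we obtain for every bounded $w$
$$|\mathcal Bw-H_{1/k}w|(x)\le Ck^{n-1}\int e^{-c\sqrt k\,d(x,y)}|w(y)|\,dv(y)+O(k^{-\infty})\sup|w|.\tag{7}$$

**Lemma 5.1.** *Let $h$ be $k$-balanced, let $\iota:F\to E$ be a morphism, and put $f=p^{-1}\iota^*h$.*

1. *The endomorphism $f$ is bounded, and $\beta f\beta\le\mathcal Bf$ on $X_E$.*
2. *Suppose that $\iota$ is invertible on $U$, with $f\ge c$ there. Let $\xi\in C_c^\infty(U)$ satisfy $0\le\xi\le1$, with $\xi=1$ near $\overline{U'}$. Then $f^{-1}\le\mathcal B(\xi f^{-1})+O(k^{-\infty})$ on $U'$.*

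**Proof.** By (1), $|s(x)|_h^2\le c_k\|s\|^2$ for $s\in W_k$. Since $F(k)$ is globally generated, $f$ is bounded. Applying the same inequality to $s=\iota(P_k(\cdot,x)e)$, for $e\in F(k)_x$, gives assertion 1.

For assertion 2, take $s\in W_k$ of norm one, and write $s=\iota(s')$ on $U$. Then $\int_U\langle fs',s'\rangle_p\,dv\le1$. For a unit vector $e\in F(k)_x$, apply (c) to $\xi s'$ and use Cauchy–Schwarz:
$$|\langle s'(x),e\rangle_p|^2\le\int\xi^2\langle f^{-1}P_k(y,x)e,P_k(y,x)e\rangle_p\,dv(y)+O(k^{-\infty}).$$
By (1), the supremum of the left side over $s$ is $c_k\langle f^{-1}(x)e,e\rangle_p$. ∎

## 6. Bounds for sections and for the determinant

### 6.1. Proof of Proposition 4.3

Normalise $\|s\|=1$, view $s$ as a morphism $\mathcal O(-m)\to E$, and put $u=|s|_h^2$. Lemma 5.1(1) and (7) give $u\le H_{1/k}u+C_mk^{-1}\sup u$. By iteration,
$$u\le H_tu+C_mt\sup u\qquad(t\in k^{-1}\mathbb N).$$
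Taking $t$ close to $1/(2C_m)$ gives $\sup u\le C'_m$.

Now choose $\tau\in k^{-1}\mathbb N$ in an interval $[\tau_m,2\tau_m]$, with $\tau_m$ so small that $C_mC'_m\tau\le1/(mV)$. Define $\varphi_0$ by $e^{\varphi_0}=H_\tau u+1/(mV)$. Then
$$u\le e^{\varphi_0},\qquad\int e^{\varphi_0}dv=1+1/m,$$
and $\varphi_0$ lies in a $C^\infty$-bounded set depending only on $m$.

Put $C_1=1+\sup|\kappa-S|$ and $\varphi_t=H_t\varphi_0+(nm+C_1)t$ for $t\le 2$. Suppose that $u\le e^{\varphi_t}$. Apply Lemma 5.1(1) with $p$ equal to $e^{\varphi_t}$ times the standard metric of $\mathcal O(-m)$. Since $f\le1$, it gives $f\le1/\beta$. Since $K(p)=-nm-\square\varphi_t$, fact (a) gives
$$\log u\le\varphi_t+k^{-1}(\square\varphi_t+nm+\kappa-S)+O_m(k^{-2})\le\varphi_{t+1/k}$$
for $k\ge k_0(m)$. So $u\le e^{\varphi_t}$ for all $t\in k^{-1}\mathbb N$ with $t\le2$.

Choose such a $t$ in $[1/m,\,1/m+1/m^2]$. By Jensen's inequality and (6),
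$$H_t\varphi_0(x)=\int\gamma\log(e^{\varphi_0}/\gamma)\,dv+\int\gamma\log\gamma\,dv\le\log(1+1/m)-n\log t-n+Ct .$$
Adding $(nm+C_1)t$ yields $\log u\le n\log m+C/m$, with $C$ independent of $m$. ∎

### 6.2. Proof of Proposition 4.4

By (1) and Cauchy–Binet, $c_k^re^{-\psi}$ is a sum of squared norms of holomorphic sections of $(\det E)(rk)$. Hence $\psi$ is integrable and bounded below.

Fix $x\in X_E$ and an orthonormal basis $e_1,\dots,e_r$ of $E(k)_x$. By (1), the sections $\sigma_a=c_k^{-1/2}\mathrm{ev}_x^*e_a$ are orthonormal, and $\sigma_a(x)=c_k^{1/2}e_a$. Let $\sigma=\sigma_1\wedge\dots\wedge\sigma_r$, and let $G(y)$ be the pointwise Gram matrix of the $\sigma_a$. Then
$$\int G\,dv=\mathrm{Id},\qquad\log\det G=\psi+\log|\sigma|^2_{h_D}.$$
With $\gamma=H_{1/k}(x,\cdot)$, concavity of $\log\det$ and (6) give
$$0\ge\int\gamma\log\det(G/\gamma)\,dv\ge H_{1/k}\big(\psi+\log|\sigma|^2_{h_D}\big)(x)-rn\log k+rn-C/k .$$
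The Poincaré–Lelong formula gives $\square\log|\sigma|^2_{h_D}\ge-nrk-A$. Therefore
$$H_{1/k}\log|\sigma|^2_{h_D}(x)\ge\log|\sigma(x)|_{h_D}^2-nr-A/k=r\log c_k-\psi(x)-nr-A/k .$$

The terms $nr$ cancel, and $\log(c_k/k^n)=O(1/k)$. We obtain $\psi\ge H_{1/k}\psi-C/k$, and after $k$ iterations $\psi\ge H_1\psi-C$. The kernel of $H_1$ has a positive lower bound, so
$$\psi(x)-\inf\psi\ge c\int(\psi-\inf\psi)\,dv-C.$$
Taking the infimum over $x$ finishes the proof. ∎

## 7. Interior regularity: proof of Proposition 4.5

We omit the index $i$ where possible. Choose open sets $U'''\Subset U''\Subset U'\Subset U$, and a cutoff $\xi$ as in Lemma 5.1. For $p$ in a bounded set, put
$$f=p^{-1}g,\qquad w=f-1,\qquad\tilde w=\xi(f^{-1}-1),\qquad b_t=\frac1k\sum_{0\le j<tk}H_{j/k}b .$$
Both $w$ and $\tilde w$ are uniformly bounded, and $|\tilde w|\le C|w|$. Also $b_t=O(t)$ in every $C^l$. From now on $d=d(x,\cdot)$, for a point $x\in U'''$.

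### 7.1. Comparison with the heat semigroup

**Lemma 7.1.** *There is $t_0>0$ with the following property. Suppose that $|w|\le\Phi:=\eta(1+d/\rho)^a$, where $a\ge0$ and $k^{-1}\le\rho^2\le t_0$. For positive $t\in k^{-1}\mathbb N$ with $t\le\rho^2$,*
$$w\le H_tw-b_t+Ct\Phi\qquad\text{on }X_E,\tag{8}$$
$$\tilde w\le H_t\tilde w+b_t+Ct\Phi+O(t^\infty)\qquad\text{on }U'',\tag{9}$$
$$|w-H_tw+b_t|\le C(t\Phi+\Phi^2)+O(t^\infty)\qquad\text{on }U''.\tag{10}$$
*The constants do not depend on $x,\eta,\rho$.*

**Proof.** By (5), $H_s\Phi\le C\Phi$ and $H_s\Phi^2\le C\Phi^2$ for $s\le\rho^2$. By (7), $|\mathcal Bw-H_{1/k}w|\le C\Phi/k$, and likewise for $\tilde w$.

Lemma 5.1(1) reads $\beta^2+\beta w\beta\le\beta+\mathcal Bw$. Since $\beta^2-\beta\ge b/k$, it gives
$$w\le H_{1/k}w-b/k+C\Phi/k.$$
Iteration proves (8).

Since $\xi f^{-1}\le1+\tilde w$, Lemma 5.1(2) gives
$$\tilde w\le H_{1/k}\tilde w+b/k+C\Phi/k+O(k^{-\infty})\qquad\text{on }U'.$$
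To iterate this local inequality we use a barrier. Take a smooth $\zeta\ge0$ equal to $1$ near $X\setminus U'$ and to $0$ near $\overline{U''}$. Choose $t_0$ so that $H_t\zeta\ge1/2$ off $U'$ for $t\le t_0$. We claim that on all of $X$
$$\tilde w\le H_t\tilde w+b_t+\frac Ck\sum_{0\le j<tk}H_{j/k}\Phi+t\,O(k^{-\infty})+C'H_t\zeta .$$
Off $U'$ this holds for large $C'$, because $\tilde w$ and $b_t$ are bounded. On $U'$ it follows from the one-step inequality and the claim at time $t-1/k$. The claim holds by induction. Since $H_t\zeta=O(t^\infty)$ on $U''$, it implies (9).

On $U'$ we have $w+\tilde w=w^2f^{-1}=O(\Phi^2)$, and elsewhere $w+\tilde w$ is bounded. We may therefore replace $\tilde w$ by $-w$ in (9), at the cost of an error $C\Phi^2+O(t^\infty)$. Together with (8), this gives (10). ∎

### 7.2. Uniform convergence

This step and the next follow the pattern of Caffarelli's argument for elliptic systems [C]. Take for $p$ the standard metric, so that $g_i$ is a matrix-valued function and $H_t$ acts on its entries. With $\Phi$ constant, (8) and (9) become
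$$g_i\le H_tg_i+Ct\quad\text{on }X_{E_i},\qquad g_i^{-1}\le H_t(1+\tilde w_i)+Ct\quad\text{on }U''.\tag{11}$$

The nonnegative matrix $H_tg_i+Ct-g_i$ has integral $O(t)$. Hence $\|g_i-H_tg_i\|_{L^1}\le Ct$, and a subsequence converges in $L^1$ to some $g_\infty$. Then $\tilde w_i\to\tilde w_\infty=\xi(g_\infty^{-1}-1)$ in $L^1$ as well.

By (11), $H_tg_\infty+Ct$ is nondecreasing in $t$. Define $g_\infty$ at every point as its limit when $t\downarrow0$. For each $x$ and $\varepsilon>0$, we then have $g_\infty\le g_\infty(x)+\varepsilon$ near $x$. Since also $H_tg_\infty(x)\to g_\infty(x)$, it follows that
$$H_t|g_\infty-g_\infty(x)|(x)\to0.$$
For $x\in U''$, this implies $H_t(1+\tilde w_\infty)(x)\to g_\infty(x)^{-1}$.

Let $x_i\to x\in U''$, and let $G$ be a limit point of $g_i(x_i)$. In (11), let $i\to\infty$ and then $t\to0$. We get $G\le g_\infty(x)$ and $G^{-1}\le g_\infty(x)^{-1}$, so $G=g_\infty(x)$. Thus $g_\infty$ is continuous on $U''$, and the convergence is locally uniform there.

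### 7.3. A Hölder estimate

Say that $(R_a)$ holds if, for all $x\in U'''$ and all large $i$, there is a metric $p$ in a fixed bounded set such that
$$|g-p|\le C(d+k^{-1/2})^a\qquad\text{on }X_E.$$

Take for $p$ the constant matrix $g(x)$, and put $\eta(\rho)=\sup|w|/(1+d/\rho)$. For small $\rho\ge k^{-1/2}$, apply (10) with $a=1$ and $t\in[\rho^2/2,\rho^2]$. On $B(x,\rho)$ we obtain
$$|w-H_tw|\le C(\rho^2+\eta(\rho)^2),\qquad|\nabla H_tw|\le C\eta(\rho)/\rho,$$
the second by (5). Since $w(x)=0$, these give
$$|w|\le C\big(\eta(\rho)\,d/\rho+\eta(\rho)^2+\rho^2\big).$$
Outside the ball this bound follows from the definition of $\eta$. Hence, for $0<\theta<1$,
$$\eta(\theta\rho)\le C\big(\theta\eta(\rho)+\eta(\rho)^2+\rho^2\big).$$

Fix $\theta\le1/2$ with $C\theta\le1/4$. By §7.2 there is $\rho_0$ such that $C^2\rho_0^2\le1/8$ and $C\eta(\rho_0)\le1/4$, for all $x\in U'''$ and all large $i$. Induction gives $\eta(\theta^j\rho_0)\le C'2^{-j}$ as long as $\theta^j\rho_0\ge k^{-1/2}$. So $(R_a)$ holds for some $a>0$.

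### 7.4. Raising the exponent

**Lemma 7.2.** *If $a>0$, then $(R_a)$ implies $(R_{a'})$ for every non-integer $a'$ with $0<a'\le\min(2a,a+2)$.*

**Proof.** We use a dyadic decomposition, as in Jaffard's criterion for pointwise smoothness [J]. Take $p$ from $(R_a)$, and put $D_t=w-H_tw+b_t$. Applying (10) with $\rho=\sqrt t$ gives
$$|D_t|\le C(d+\sqrt t)^{a'}$$
on $U''$. Off $U''$ the same bound holds, since $d\ge c$ there.

Let $t_j=2^j/k$ for $0\le j\le J$, where $t_0^*/2<t_J\le t_0^*$ and $t_0^*$ denotes the time bound in Lemma 7.1. Put $v_j=H_{t_j}D_{t_j}$ for $j<J$, and $v_J=H_{t_J}w-b_{t_J}$. The identity $b_{2t}=b_t+H_tb_t$ gives $D_{2t}-D_t=H_tD_t$. So, for every $j_*\le J$,
$$w=D_{t_{j_*}}+\sum_{j\ge j_*}v_j,\qquad|\nabla^lv_j|\le Ct_j^{-l/2}(d+\sqrt{t_j})^{a'},$$
where the derivative bounds follow from (5).

Let $T_j$ be the Taylor polynomial of $v_j$ at $x$, of degree $\lfloor a'\rfloor$. Its coefficients of degree $l$ are $O(t_j^{(a'-l)/2})$. Therefore $T=\sum_jT_j$ has bounded coefficients.

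At a point near $x$, take $j_*$ to be the least index with $t_{j_*}\ge d^2$. Then
$$|w-T|\le|D_{t_{j_*}}|+C\sum_{j\ge j_*}d^{\lceil a'\rceil}t_j^{(a'-\lceil a'\rceil)/2}+C\sum_{j<j_*}\sum_{l<a'}d^lt_j^{(a'-l)/2}\le C(d+k^{-1/2})^{a'},$$
because the sums are geometric.

For large $k$, the Hermitian part of $p(1+T)$ is uniformly positive on a fixed ball about $x$. Gluing it to $p$ with a cutoff gives the metric required in $(R_{a'})$. ∎

It follows that $(R_a)$ holds for every $a$.

### 7.5. Derivatives and the limiting equation

Work in local holomorphic frames on $U$, with $\mathcal O(1)$ having weight $e^{-\varphi}$. By (1), the matrix $g^{-1}$ equals
$$c_k^{-1}e^{-(k-m)\varphi}\sum_as_as_a^*$$
for holomorphic vector-valued functions $s_a$. On balls of radius $1/k$, the weight $e^{-(k-m)\varphi}$ varies by a bounded factor. Cauchy's estimates give $|\nabla^lg^{-1}|\le C_lk^l$, and hence $|\nabla^lg|\le C_lk^l$.

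On $B(x,1/k)$, property $(R_a)$ gives $|g-p|\le Ck^{-a/2}$. Interpolating with the bounds up to order $2l$ gives
$$|\nabla^l(g-p)(x)|\le Ck^{l-a/4}.$$
Choose $a\ge4l$. Since $U'''$ was arbitrary, a diagonal subsequence is bounded in every $C^l_{\rm loc}(U)$ and converges smoothly.

We may now choose $p$ in a bounded set with $p=g$ on $U''$. Then $|w|\le C_ad^a$ for every $a$. Apply (10) at $x$, with $t=\rho^2=1/k$. It gives $b=O(k^{-\infty})$ on $U'''$. Since $b$ is bounded in every $C^l$, interpolation gives the same estimate locally for its derivatives. Fact (a) of §5 finally yields
$$K(g)+S-\kappa=O(1/k)$$
in every $C^l_{\rm loc}(U)$. This proves Proposition 4.5, and completes the proofs of Theorems 4.1 and 4.2. ∎

## References

[A] A. Andersson, *Quantization of Yang–Mills metrics on holomorphic vector bundles*, arXiv:1903.05342.

[AH] M. Atiyah, F. Hirzebruch, *Analytic cycles on complex manifolds*, Topology 1 (1962).

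[BS] S. Bando, Y.-T. Siu, *Stable sheaves and Einstein–Hermitian metrics*, in Geometry and Analysis on Complex Manifolds, World Scientific, 1994.

[BGV] N. Berline, E. Getzler, M. Vergne, *Heat Kernels and Dirac Operators*, Springer, 1992.

[C] L. Caffarelli, *Regularity theorems for weak solutions of some nonlinear systems*, Comm. Pure Appl. Math. 35 (1982).

[DLM] X. Dai, K. Liu, X. Ma, *On the asymptotic expansion of Bergman kernel*, J. Differential Geom. 72 (2006).

[DW] G. Daskalopoulos, R. Wentworth, *Convergence properties of the Yang–Mills flow on Kähler surfaces*, arXiv:math/0410055.

[Do] S. Donaldson, *Infinite determinants, stable bundles and curvature*, Duke Math. J. 54 (1987).

[Dr] C. Drouet, *Approximation de métriques de Yang-Mills pour un fibré $E$ à partir de métriques induites de $H^0(X,E(n))$*, arXiv preprint, March 1999.

[GSTW] D. Greb, B. Sibley, M. Toma, R. Wentworth, *Complex algebraic compactifications of the moduli space of Hermitian-Yang-Mills connections on a projective manifold*, arXiv:1810.00025.

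[HK1] Y. Hashimoto, J. Keller, *A variational approach to the Hermitian–Einstein metrics and the Quot-scheme limit of Fubini–Study metrics*, arXiv:1907.05770.

[HK2] Y. Hashimoto, J. Keller, *Quot-scheme limit of Fubini–Study metrics and its applications to balanced metrics*, arXiv:2101.00996.

[HL] D. Huybrechts, M. Lehn, *The Geometry of Moduli Spaces of Sheaves*, 2nd ed., Cambridge, 2010.

[IP] L. Ioos, L. Polterovich, *Quantization of symplectic fibrations and canonical metrics*, arXiv:2112.00419.

[J] S. Jaffard, *Pointwise smoothness, two-microlocalization and wavelet coefficients*, Publ. Mat. 35 (1991).

[KS] J. Keller, R. Seyyedali, *Quantization of Donaldson's heat flow over projective manifolds*, arXiv:1411.2716.

[La] S. Langton, *Valuative criteria for families of vector bundles on algebraic varieties*, Ann. of Math. 101 (1975).

[LM] K. Liu, X. Ma, *A remark on "Some numerical results in complex differential geometry"*, arXiv:math/0601260.

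[MM] X. Ma, G. Marinescu, *Holomorphic Morse Inequalities and Bergman Kernels*, Birkhäuser, 2007.

[Se] R. Seyyedali, *Numerical algorithm for finding balanced metrics on vector bundles II: the non-simple case*, arXiv:2611.34339.

[SW] B. Sibley, R. Wentworth, *Analytic cycles, Bott–Chern forms, and singular sets for the Yang–Mills flow on Kähler manifolds*, Adv. Math. 279 (2015).

[Si1] C. Simpson, *Constructing variations of Hodge structure using Yang–Mills theory and applications to uniformization*, J. Amer. Math. Soc. 1 (1988).

[Si2] C. Simpson, *Moduli of representations of the fundamental group of a smooth projective variety I*, Publ. Math. IHÉS 79 (1994).

[T] G. Tian, *On a set of polarized Kähler metrics on algebraic manifolds*, J. Differential Geom. 32 (1990).

[U] K. Uhlenbeck, *Connections with $L^p$ bounds on curvature*, Comm. Math. Phys. 83 (1982).

[UY] K. Uhlenbeck, S.-T. Yau, *On the existence of Hermitian-Yang-Mills connections in stable vector bundles*, Comm. Pure Appl. Math. 39 (1986).

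[W1] X. Wang, *Balance point and stability of vector bundles over a projective manifold*, Math. Res. Lett. 9 (2002).

[W2] X. Wang, *Canonical metrics on stable vector bundles*, Comm. Anal. Geom. 13 (2005).
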